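# Multi-mode time-periodic solutions of the Einstein–scalar field equations near anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spherically symmetric Einstein equations with negative cosmological constant in dimension 4+1, coupled to a real massless scalar field with Dirichlet conditions at infinity. The linearized problem is completely resonant. Maliborski and Rostworowski asked whether there are time-periodic solutions which do not bifurcate from a single linear mode. We prove that there are. For every large integer $K$ we construct a solution of minimal period $2\pi K$ and amplitude of order $K^{-1/2}$. After rescaling, these solutions converge to a fixed linear wave packet, two of whose modes contribute to the derivative of the field at the centre in an essentially arbitrary ratio.

## 1. Introduction and set-up

For metrics of the form
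$$\cos^{-2}x\,\big(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\,d\Omega_3^2\big),\qquad 0\le x<\pi/2,$$
the *Einstein–massless scalar field system* reads [12]
$$(c^{-1}\phi_t)_t=\mu^{-1}(\mu c\phi_x)_x,\quad \delta_x=-\sin x\cos x\,(\phi_x^2+c^{-2}\phi_t^2),\quad A_x=\frac{q(1-A)}{\sin x\cos x}+A\delta_x,\tag{1.1}$$
where $c=Ae^{-\delta}$, $\mu=\tan^3x$ and $q=3-\cos2x$. A solution is called *regular of class $C^n$* if $A>0$, $\delta$ and $\phi/\cos^4x$ extend to $C^n$ functions, even and $\pi$-periodic in $x$. This includes regularity at the centre and the Dirichlet condition at infinity.

Anti-de Sitter space is the solution $\phi=\delta=0$, $A=1$. Numerical work [5] indicates that it is unstable. Maliborski and Rostworowski [12] constructed, formally and numerically, periodic solutions issuing from single linear modes. They left open whether there are periodic solutions which do not bifurcate from one mode. The rigorous literature around [12] deals with semilinear models [4], [6] and with the interaction coefficients of (1.1) [7]. For one of these models, three periodic solutions of large amplitude were validated by computer in [10]. Multi-mode states were found numerically for the averaged equations in [1], and for a complex field in [8].

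We answer the question by following the idea of Gentile and Procesi [11] for the resonant Schrödinger equation. One solves the bifurcation equation with a packet of modes, tuning the amplitudes so that the nonlinear frequencies are commensurate. One proves non-degeneracy by arithmetic, and keeps the renormalized frequencies fixed by means of counterterms.

Set $L_\varphi=-\mu^{-1}\partial_x(\mu\varphi\,\partial_x)$ and $L=L_1$. The equation linearized at anti-de Sitter space is $\phi_{tt}+L\phi=0$, and
$$Le_j=\omega_j^2e_j,\qquad \omega_j=4+2j,\qquad e_j=\text{const}\cdot\cos^4x\,P_j^{(1,2)}(\cos2x),\qquad j\ge0 .$$
We normalize so that the functions $\hat e_j=\omega_je_j$ are orthonormal in $L^2(\mu\,dx)$, with $\hat e_j(0)=2\sqrt{(j+1)(j+2)(j+3)}$. Our wave packets have the form
$$\psi_0(t,\tau,x)=\sum_{k\ge0}a_k\cos(\omega_{kJ}t-k\tau)\,e_{kJ}(x),\tag{1.2}$$
where $J\ge1$ is an integer and the $a_k$ are real and decay exponentially. A packet is *admissible* if it solves the bifurcation equation and satisfies the conditions (A1)–(A3) of Section 2.

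**Theorem 1.** *Let $\psi_0$ be an admissible packet and let $n\ge2$. For every sufficiently large integer $K$, with $\varepsilon=1/K$, the system (1.1) has a $2\pi K$-periodic solution, regular of class $C^n$, such that*
$$\big\|\cos^{-4}x\,\big(\phi-\sqrt\varepsilon\,\psi_0(t,\varepsilon t,x)\big)\big\|_{C^n}\le C\varepsilon^{3/2},\qquad \|A-1\|_{C^n}+\|\delta\|_{C^n}\le C\varepsilon .\tag{1.3}$$

To set up the problem, let $\mathcal S$ be the space of functions $\cos^4x\,\varphi(x)$ with $\varphi$ smooth, even and $\pi$-periodic. These are the series in the $e_j$ with rapidly decreasing coefficients. On $\mathcal S$ define $\mathcal G=-L^{-1}L_qL^{-1}$, so that $v=\mathcal Gg$ solves $\mu^{-1}(\mu v_x/q)_x=g$. Write
$$\phi=\sqrt\varepsilon\,\psi,\qquad c=1+\varepsilon u,\qquad u=b+v,\qquad \lambda=1+\varepsilon\alpha,$$
where $\alpha$ is a number determined by the packet. We solve $F(w)=0$ for $w=(\psi,v,\beta,b)$, where
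$$\begin{aligned}F_1&=\Box_c\psi:=(c^{-1}\psi_t)_t+L_c\psi,\\ F_2&=v-\mathcal G\Big[\Big(c+\frac{\sin2x}{2q}c_x\Big)(\psi_x^2+c^{-2}\psi_t^2)\Big],\\ F_3&=\beta_t+c(1+\beta_x)-\lambda .\end{aligned}\tag{1.4}$$
Here $\psi$ and $v$ take values in $\mathcal S$ and are even in $t$, and $b\in\mathbb R$. The function $\beta$ is $\pi$-periodic in $x$ and odd under $(t,x)\to(-t,-x)$.

If $F_1=F_2=0$, then $e^{-\delta}=c+c_x\sin2x/(2q)$ and $A=ce^\delta$ solve (1.1). The remaining Einstein equation, the momentum constraint, is the vanishing of $Y=A_t\sin^2x/\cos^4x+2\mu A\phi_x\phi_t$. It holds because (1.1) gives $Y_x=\delta_xY$, and $Y=0$ at $x=0$. The equation $F_3=0$ fixes the rotation number $\lambda$ of the light rays, and $b$ is the corresponding counterterm.

At $\varepsilon=0$, $F_1$ and $F_3$ reduce to the operators $\partial_t^2+L$ and $\partial_t+\partial_x$. We call *Q equations* the projections on their kernels, and *P equations* the complementary projections. The study of the Q equations gives the second result.

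**Theorem 2.** *Let $\mathcal R\subset(0,\infty)$ be a non-empty open interval and let $\varsigma>0$. For every sufficiently large $J$ there is an admissible packet (1.2) for which the amplitudes $p_k=a_k\hat e_{kJ}(0)$ of the modes in $\partial_t\psi_0|_{x=0}$ satisfy*
$$p_0>0,\qquad p_1/p_0\in\mathcal R,\qquad \sum_{k\ge2}|p_k|\le\varsigma p_1 .$$

For the resulting solutions, $\varepsilon^{-1/2}\phi$ converges on bounded time intervals to $\psi_0(t,0,x)$, which is not a one-mode solution. The frequencies $4$ and $\omega_J-1/K$ both occur, so the minimal period is $2\pi K$.

Several tools are borrowed. Long-period orbits of this kind go back to Birkhoff and Lewis; see [2] for semilinear equations. Badly approximable frequencies are used as in [3], a change of variables in the linearized equation as in [14], and approximate inverses as in [16].

## 2. Lindstedt series expansion

Introduce the slow time $\tau=\varepsilon t$ and replace $\partial_t$ by $\partial_t+\varepsilon\partial_\tau$ in (1.4). Functions are now $\pi$-periodic in $t$ and $2\pi$-periodic in $\tau$, and time reversal acts on both variables. The equations become
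$$\begin{aligned}&(\partial_t^2+L)\psi+\varepsilon\big[2\psi_{t\tau}-(u\psi_t)_t+L_u\psi\big]=O(\varepsilon^2),\qquad v=\mathcal G[\psi_x^2+\psi_t^2]+O(\varepsilon),\\ &(\partial_t+\partial_x)\beta+\varepsilon\big[\beta_\tau+u(1+\beta_x)-\alpha\big]=0 .\end{aligned}\tag{2.1}$$
At order zero, $\psi=\mathrm{Re}\sum z_j(\tau)e^{i\omega_jt}e_j$, and $\beta$ depends only on $\theta=x-t$ and $\tau$. Moreover $v_x=qM/\mu$, where
$$M=\int_0^x\mu(\psi_x^2+\psi_t^2)=\tfrac12\mathrm{Re}\sum_{j,k}\Big[z_j\bar z_ke^{i(\omega_j-\omega_k)t}M^-_{jk}+z_jz_ke^{i(\omega_j+\omega_k)t}M^+_{jk}\Big],$$
$$M^\pm_{jk}=\int_0^x\mu\,(e_j'e_k'\mp\omega_j\omega_ke_je_k)=\mu\,\frac{\omega_je_je_k'\pm\omega_ke_ke_j'}{\omega_j\pm\omega_k}.\tag{2.2}$$
The last expression holds when its denominator is not zero. Put
$$M_j=\tfrac12M^-_{jj},\qquad S_j=\tfrac12M^+_{jj}=\tfrac12\mu e_je_j',\qquad (f,g)=\int_0^{\pi/2}\frac q\mu fg\,dx,\qquad \|f\|^2=(f,f).$$
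Let $\mathcal H(z)$ be the average of $\|M\|^2$ over $t$. Testing the first bracket in (2.1) against linear solutions gives the Q equation
$$i\omega_j^{-1}\partial_\tau z_j+bz_j=\mathcal N_j(z):=\tfrac12\,\partial\mathcal H/\partial\bar z_j .\tag{2.3}$$

We use the selection rule of Craps, Evnin and Vanhoof [9]: the resonances $\omega_j=\omega_{j_1}+\omega_{j_2}+\omega_{j_3}$ have zero coefficient in the averaged system. Therefore, with real coefficients,
$$\mathcal N_j=\sum_{j_1-j_2+j_3=j}C_{jj_1j_2j_3}z_{j_1}\bar z_{j_2}z_{j_3}.$$
The part of $\mathcal H$ depending only on the moduli is $\sum G_{jk}|z_j|^2|z_k|^2$, with
$$G_{jj}=\|M_j\|^2+\tfrac12\|S_j\|^2,\qquad G_{jk}=(M_j,M_k)+\tfrac14\|M^+_{jk}\|^2+\tfrac14\|M^-_{jk}\|^2\quad(j\ne k).\tag{2.4}$$
We also set $G_{j\infty}=(M_j,2x/\pi)$.

Since $e_j'$ is a multiple of $\sin x\cos^3x\,P_j^{(2,1)}(\cos2x)$, the classical estimates for Jacobi polynomials [15, Theorems 7.32.2 and 8.21.13] give
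$$0\le M_j'\le C\min(1,\omega_jx)^3,\qquad |M_j'-2/\pi|\le C(1+\omega_j\sin2x)^{-1}.\tag{2.5}$$
We write $\bar u$ and $\bar v$ for the averages of $u$ and $v$ over $t$ at fixed $(\theta,\tau)$.

**Lemma 1.** *One has*
$$\bar v=\mathrm{Re}\sum_{j,k} C'_{jk}z_j\bar z_ke^{-in\theta},\qquad n=\omega_j-\omega_k,\qquad C'_{jk}=-\frac1\pi\Big(M^-_{jk},\frac{\sin nx}{n}\Big),$$
*with $C'_{jj}=-G_{j\infty}$. Each coefficient $C_{jj_1j_2j_3}$ or $C'_{jk}$ is bounded by $C\log\omega_{\min}$, where $\omega_{\min}$ is the smallest frequency involved.*

*Proof.* By the Cauchy–Schwarz inequality and (2.5),
$$|M^\pm_{jk}|\le2\sqrt{M_jM_k}\le Cx\min(1,\omega_jx,\omega_kx)^{3/2}.$$
Since $q/\mu\le Cx^{-3}$, the bounds follow. The formula for $C'_{jk}$ is an integration by parts.

It remains to show that $M^+_{jk}$ does not contribute to $\bar v$. This means that $qM^+_{jk}/\mu$ has no harmonic $\sin Nx$, where $N=\omega_j+\omega_k$. The eigenvalue equation gives
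$$e_j=\text{const}\cdot\Big(\cos\omega_jx+\frac{3\omega_j}{\omega_j-1}\cos(\omega_j-2)x+\dots\Big),$$
where the dots denote lower harmonics. By (2.2), $M^+_{jk}/\mu$ is a multiple of $\sin Nx+6\sin(N-2)x+\dots$. After multiplication by $3-\cos2x$, the coefficient of $\sin Nx$ is $3-3=0$. ∎

The packet (1.2) corresponds to $z_{kJ}=a_ke^{-ik\tau}$, all other $z_j$ being zero. For it, (2.3) becomes the bifurcation equation
$$(b+k/\omega_{kJ})\,a_k=\mathcal N_{kJ}(a),\qquad k\ge0 .\tag{2.6}$$
By Lemma 1, $\bar u$ depends only on $\zeta=\theta+\tau/(2J)$. Suppose that $\bar u+1/(2J)>0$. Then the other Q equation, $\beta_\tau+\bar u(1+\beta_\theta)=\alpha$, has an odd periodic solution $\beta_0(\zeta)$, given by
$$1+\beta_0'=\frac{\alpha+1/(2J)}{\bar u+1/(2J)},\qquad \alpha+\frac1{2J}=\text{harmonic mean of }\ \bar u+\frac1{2J}.\tag{2.7}$$
This defines $\alpha$.

Linearize (2.3) at the packet, with variations $\dot z_j=\sum_lh_{jl}e^{-il\tau}$, $h_{jl}\in\mathbb R$. From now on a dot denotes a variation. The linearized operator preserves each *sector* $\{(j,l):|j-Jl|=r\}$, $r\ge0$. By Lemma 1, its restriction $\mathcal A_r$ to a sector is bounded on $\ell^2$, with entries decaying exponentially in $|j-j'|$.

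Let $\langle\cdot\rangle$ be the average over all variables with respect to Lebesgue measure. Set
$$\ell(h,\dot b)=\langle(1+\beta_0')^2\dot u\rangle,$$
where $\dot u$ is the variation of $b+\mathcal G[\psi_x^2+\psi_t^2]$. A solution of (2.6) is *admissible* if the following conditions hold.

**(A1)** $\bar u+1/(2J)>0$ and $|\beta_0'|\le1/10$.

**(A2)** The operators $\mathcal A_r$, $r\ge1$, are invertible on $\ell^2$. The map $(h,\dot b)\mapsto(\mathcal A_0h+\dot b\,a,\ \ell(h,\dot b))$ is invertible on $\ell^2\times\mathbb R$.

**(A3)** There are $\gamma>0$ and $m_0$ such that, for all integers $l,m$,
$$|2m(l+\alpha m)|\ge\gamma\quad(m\ge1),\qquad |2m(l+\alpha m)+\kappa|\ge\gamma\quad(m\ge m_0).$$

The real number $\kappa$ is an effective mass, defined in (3.4). It depends smoothly on the packet.

The proof of Theorem 1 has two steps. The first produces approximate solutions.

**Proposition 1.** *For an admissible packet, (2.1) has a formal solution $\sum\varepsilon^nw_n$ with smooth coefficients, in which $w_0$ is the term of order zero described above.*

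*Proof.* We use smooth functions having finitely many Fourier components for the circle action $(t,\tau)\to(t+\vartheta,\tau+2J\vartheta)$. This class contains $w_0$ and is preserved by all the operations in (2.1). A linear solution in this class meets only finitely many sectors.

Suppose that $w_0,\dots,w_{n-1}$ are known. The P equations at order $n$ determine the range components of $\psi_n$ and $\beta_n$, because their divisors are non-zero integers. The equation for $v$ expresses $v_n$ in terms of $\psi_n$.

The Q equations at order $n+1$ are then linear in $b_n$ and in the kernel components $h$ and $\dot\beta$ of $\psi_n$ and $\beta_n$. The first is the linearization of (2.3), with a known source. The second is
$$(\partial_\tau+\bar u\partial_\theta)\dot\beta+(1+\beta_0')\overline{\dot u}=\text{known}.$$
In the coordinate $\theta+\beta_0$ the vector field has constant speed $\alpha$. By (A3), this equation has a smooth odd solution exactly when $\ell(h,b_n)$ takes one prescribed value. By (A2) we can solve for $(h,b_n)$, first in the sectors $r\ge1$ and then in the sector $0$.

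The iterated commutators of the sector operators with multiplication by $j$ are bounded. Hence their inverses preserve rapid decrease, and $h$ is smooth. The vector field commutes with the circle action, so $\dot\beta$ is also in the required class. ∎

We now return to $2\pi K$-periodic functions of $t$, whose frequencies are $\nu\in\varepsilon\mathbb Z$. For $\mathcal S$-valued functions put
$$\|h\|_s^2=\sum(\nu^2+\omega_j^2)^s|h_{\nu j}|^2,$$
where $h_{\nu j}$ are the coefficients in the basis $e^{i\nu t}\hat e_j$. For $\beta$ and $F_3$ we use the usual Sobolev norms, with normalized measure.

These norms and the $C^s$ norms control each other up to a fixed loss of derivatives and a factor $K^{1/2}$. So $F$ and its first two derivatives satisfy the usual tame estimates, with a fixed loss $s_0$ and constants polynomial in $K$.

Let $w^*$ be the series of Proposition 1, truncated at an order $n_*\ge3$ and evaluated at $\tau=\varepsilon t$. It is bounded in every $C^s$ uniformly in $K$, and $F(w^*)=O(\varepsilon^{n_*})$ in every $C^s$. The second step is the following.

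**Proposition 2.** *There is $s_1\ge s_0$ with the following property. For each $S\ge s_1$ there is $C_1\ge3$, independent of $n_*$, such that the following holds for large $K$, with $\Theta=K^{C_1}$. For every smooth $w$ with $\|w-w^*\|_{s_1}\le\Theta^{-1}$ there is $\dot w$ satisfying*
$$\|\dot w\|_{s_0}\le\Theta\|F(w)\|_{s_1},\qquad \|\dot w\|_S\le\Theta\,(1+\|w-w^*\|_{S+s_1}),$$
$$\|F(w)+F'(w)\dot w\|_0\le\Theta\|F(w)\|_{s_1}^2 .$$

## 3. Renormalization and proof of Theorem 1

Throughout this section $w$ is as in Proposition 2, and constants are independent of $K$ and $w$. We write $W_s=1+K\|w-w^*\|_{s+C}$, where the loss $C$ is independent of $s$ and may be increased finitely many times. We take $s_1$ so large that $W_s\le2$ for the fixed low indices used below.

We first transfer the linear problem to a flat string. Identify $\hat e_j$ with $\sqrt2\sin\omega_jx$, and add an auxiliary mode $j=-1$, with $\omega_{-1}=2$. The space becomes that of all odd $\pi$-periodic functions, and $L$ becomes $\Lambda^2$, where $\Lambda=|\partial_x|$. On the auxiliary mode we let $\Box_c$ act as $\partial_t^2+4+\varepsilon$. This mode enters no other term of the linearized equations.

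A matrix $T(t)$ has *order $p$* if all the seminorms
$$|T|_s=\sup_{n+n'\le s}\ \sup_{t,i,j}\ (1+|i-j|)^{n'}\omega_j^{-p}|\partial_t^nT_{ij}|$$
are finite. It is *regular* if $\omega_j^{-p}T_{j+n,j}$ has a limit $T^{(n)}$ as $j\to\infty$, for each $n$. Its *symbol* is then $\sum T^{(n)}e^{2inx}$.

Orders add under products, and regularity is preserved. By interpolation, products and Neumann series obey tame estimates. All the matrices below satisfy $|T|_s\le C_sW_s$, and hence
$$\|Th\|_s\le C_s\big(\|\Lambda^ph\|_s+W_s\|\Lambda^ph\|_0\big).\tag{3.1}$$

**Lemma 2.** *Let $\varphi$ be smooth, even and $\pi$-periodic. Consider the matrices of multiplication by $\varphi$ in the basis $\hat e_j$ (bordered by zeros) and in the sine basis. Both are regular of order $0$, and their difference is regular of order $-2$. The seminorms are bounded by $C_s\|\varphi\|_{C^{s+4}}$.*

*Proof.* For $\varphi=\cos2x$ the first matrix is the Jacobi matrix of the polynomials $P_j^{(1,2)}$. Its diagonal entries are $3/((2j+3)(2j+5))$, and its off-diagonal entries are
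$$\tfrac12\sqrt{1-9/(2j+3)^2}.$$
The corresponding entries of the second matrix are $0$ and $1/2$.

For $\varphi=\cos2nx$, apply the $n$-th Chebyshev polynomial to these two matrices. The results have bandwidth $n$ and norm at most $1$. For $j>2n$, column $j$ involves only indices larger than $j/2$. Telescope the Chebyshev recurrence, using that the polynomials of the second kind are bounded by $n+1$. This bounds the difference of the columns by $Cn^2\omega_j^{-2}$, and shows that its entries, multiplied by $\omega_j^2$, converge along diagonals. For $j\le2n$ the same bound is trivial. Now sum the Fourier series of $\varphi$. ∎

We have the identities
$$L_\varphi=\tfrac12\big(\varphi L+L\circ\varphi-(L\varphi)\big),\qquad \varphi_x\partial_x=\tfrac12\big([\varphi,L]+(L\varphi)\big),$$
where $(L\varphi)=-\varphi_{xx}-6\varphi_x/\sin2x$ is smooth and even. Thus $\varphi_x\partial_x$ is regular of order $1$, and $\mathcal G$ is regular of order $-2$. Also, $L_\varphi$ differs from the flat operator $-\partial_x\varphi\,\partial_x$ by a regular matrix of order $0$.

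Consider the equation $F'(w)\dot w=(g_1,g_2,g_3)$, with $\dot w=(h,\dot v,\dot\beta,\dot b)$. Its second component has the form
$$\dot v-\varepsilon T_0\dot v=T_1h+T_2h_t+\varepsilon\dot b\,v_*+g_2,$$
where $T_0,T_1$ have order $-1$, $T_2$ has order $-2$, and $v_*$ is smooth. We solve it by a Neumann series, and move the contribution of $g_2$ to the other right-hand sides. The first component is
$$\Box_ch+\varepsilon\big[-(c^{-2}\psi_t\dot u)_t+\dot u\,L\psi-\psi_x\dot v_x\big],\qquad \dot u=\dot b+\dot v .$$
Let $\Box^0_c=\partial_tc^{-1}\partial_t-\partial_xc\,\partial_x$ be the flat wave operator. By Lemma 2 and the identities above, this component equals
$$\Box_c^0h+\varepsilon(Bh+\dot b\,h_*),\qquad B=B_0+B_1\partial_t+B_2\partial_t^2 .\tag{3.2}$$
Here $B_n$ has order $-n$ and $\|h_*\|_s\le C_sW_s$. In low seminorms,
$$B_n=B_n^0(t,\varepsilon t)+O(\varepsilon),\tag{3.3}$$
where the matrices $B_n^0(t,\tau)$ are regular and depend only, and smoothly, on the packet. Let $V_n(t,\tau,x)$ be their symbols, and define
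$$V_\pm=V_0\pm iV_1-V_2,\qquad \kappa=\tfrac12\langle V_++V_-\rangle .\tag{3.4}$$

Next we straighten the light rays. Put $\tilde c=(\lambda-\beta_t)/(1+\beta_x)$, so that $c-\tilde c=F_3/(1+\beta_x)$. Define $\Phi(t,x)=(\sigma,y)$ by
$$y-\lambda\sigma=x-\lambda t+\beta(t,x),\qquad y+\lambda\sigma=x+\lambda t-\beta(t,-x).$$
By (A1), $\Phi$ is a diffeomorphism which respects the periods and the parities. If $h=f\circ\Phi$ and $c_\pm=\tilde c(t,\pm x)$, then
$$(\lambda f_y^2-\lambda^{-1}f_\sigma^2)\,d\sigma\,dy=-\frac{2}{c_++c_-}(h_t+c_+h_x)(h_t-c_-h_x)\,dt\,dx .$$
The two sides are the quadratic forms of $\Box_\lambda=\lambda^{-1}\partial_\sigma^2-\lambda\partial_y^2$ and of an operator $\Box^0_\beta$. The coefficients of $\Box_\beta^0-\Box_c^0$ are bounded by $F_3$ and its derivatives.

We replace $\Box_c^0$ by $\Box^0_\beta$ in (3.2). Define $\tilde B$ by $\langle f'\tilde Bf\rangle=\langle(f'\circ\Phi)B(f\circ\Phi)\rangle$, and transform $h_*$ into $f_*$ in the same way. With $\mathsf d=\varepsilon^{-1}\Box_\lambda$, we are led to the system
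$$(\mathsf d+\tilde B)f+\dot b\,f_*=g,\qquad \langle(1+\beta_x)^2\dot u\rangle=g_0 .\tag{3.5}$$
The second equation will be the solvability condition for $\dot\beta$.

**Lemma 3.** *Set $[f]_s=\|f\|_s+\|\Box_\lambda f\|_s$. Then $\|\tilde Bf\|_s\le C_s([f]_s+W_s[f]_0)$.*

*Proof.* Solve the expression of $\Box_\beta^0h$ for $h_{tt}$ and apply $\Lambda^{-2}$. This bounds $\|\Lambda^{-2}h_{tt}\|_s$ by
$$C_s\big(\|\Box_\beta^0h\|_s+\|h\|_s+\|\Lambda^{-1}h_t\|_s\big),$$
plus $W_s$ times the same expression at index $0$. The last term is absorbed by the inequality $\|\Lambda^{-1}h_t\|_s^2\le\|h\|_s\|\Lambda^{-2}h_{tt}\|_s$. Now use (3.1) and the tame estimates for composition with $\Phi^{\pm1}$. ∎

The eigenfunctions of $\mathsf d$ are $\cos\nu\sigma\sin my$, with $m\ge2$ even and $\nu=m-\varepsilon l\ge0$. We label them by the *sites* $(l,m)$. The eigenvalues satisfy
$$\mathsf d_{l,m}=(l+\alpha m)(m+\nu/\lambda),\qquad |\mathsf d_{l,m}|\ge m|l+\alpha m|\ge\gamma/2 .$$

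Given $R$, call a site *singular* if $m|l+\alpha m|\le R$. At such a site $\mathsf d_{l,m}=2m(l+\alpha m)+O(\varepsilon R^2)$. For $m>2R$ there is at most one singular site with given $m$. Applying (A3) to the difference of two of them, with $m<m'$, we get
$$m'-m\ge\gamma m/(4R).\tag{3.6}$$

**Lemma 4.** *Fix $R$. As $K,m,m'\to\infty$, the matrix element of $\tilde B-\kappa$ between singular sites $(l,m)$ and $(l',m')$ tends to zero.*

*Proof.* Put $E_\pm=e^{i(my\pm\nu\sigma)}$, regarded as functions of $(t,x)$. Their phases are $m(y\pm\lambda\sigma)$, up to a function with bounded derivatives. By non-stationary phase, their $x$-frequencies lie in $[m/4,4m]$, up to errors $O(m^{-3})$. The same holds after multiplication by a function which is bounded in a fixed $C^s$.

We also have
$$\partial_t^nE_\pm-(\pm\partial_x)^nE_\pm=O(\varepsilon m^n+m^{n-1})\,E_\pm,\qquad n=1,2 .$$
Therefore $\Lambda^{-n}\partial_t^nE_\pm=(\pm i)^nE_\pm+o(1)$ in $L^2$, after projection on positive frequencies.

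The positive-frequency part of $h=\cos\nu\sigma\sin my$ is $(E_++E_-)/(4i)+o(1)$. On high positive frequencies, a regular matrix of order $0$ acts as multiplication by its symbol, up to $o(1)$. By (3.3), the positive-frequency part of $Bh$ is
$$(V_+E_++V_-E_-)/(4i)+o(1),$$
with $V_\pm$ evaluated at $\tau=\varepsilon t$.

Pair this with the function attached to $(l',m')$. The terms $E_\pm\overline{E'_\mp}$ oscillate with frequency $\nu+\nu'\to\infty$. If the sites differ, the terms $E_\pm\overline{E'_\pm}$ oscillate with frequency $|m-m'|\to\infty$, by (3.6). All these contributions tend to zero. If the sites coincide, the remaining terms tend to $\langle V_++V_-\rangle/8=\kappa/4$, while the eigenfunction has mean square $1/4$. ∎

**Lemma 5.** *For each integer $s\ge1$ and all large $K$,*
$$\|\mathsf df\|_s\le C_s\big(\|(\mathsf d+\tilde B)f\|_s+W_s[f]_0\big).$$
*Moreover $\mathsf d+\tilde B$ is Fredholm of index zero from $\{f:\mathsf df\in H^s\}$ to $H^s$.*

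*Proof.* Let $g=(\mathsf d+\tilde B)f$. Split $f=f_{\rm reg}+f_{\rm low}+f_{\rm high}$, where the last two terms are carried by the singular sites with $m<m_1$ and $m\ge m_1$ respectively. Then
$$[f_{\rm reg}]_s\le(R^{-1}+\varepsilon)\|\mathsf df\|_s,\qquad [f_{\rm low}]_s\le Cm_1^s[f]_0 .$$
For $R$ large and $\varepsilon R\le1$, Lemma 3 gives
$$\|\mathsf df\|_s\le C_s\big(\|g\|_s+\|f_{\rm high}\|_s\big)+C_{s,m_1}W_s[f]_0,\tag{3.7}$$
with $C_s$ independent of $R$ and $m_1$.

Let $t_{mm'}$ be the entries of $\tilde B-\kappa$ on the high singular sites. Lemma 3, at the indices $0$ and $s+1$, yields
$$m^s|t_{mm'}|\le C_s\,m'^s\min(m/m',m'/m)+C_sW_s\,m^{-1}\mathbf 1_{m'\le m}.$$
We apply Schur's test, using the lacunarity (3.6).

- The last term contributes at most $CW_s\|f\|_0$.
- The first term, restricted to pairs whose ratio exceeds $Z$, gives an operator of norm at most $C_{s,R}/Z$ on $H^s$.
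- Each row and each column has a bounded number of other entries, and these tend to zero by Lemma 4.

Thus, for $m_1$ and $K$ large, $\|tf_{\rm high}\|_s\le\frac\gamma4\|f_{\rm high}\|_s+CW_s[f]_0$. On these sites $|\mathsf d+\kappa|\ge\gamma/2$, by (A3). Projecting the equation on them gives
$$\tfrac\gamma4\|f_{\rm high}\|_s\le\|g\|_s+C_s(R^{-1}+\varepsilon)\|\mathsf df\|_s+CW_s[f]_0 .$$
Choose $R$, then $m_1$, then $K$. Together with (3.7), this proves the estimate.

The same proof applies to $\vartheta\tilde B+(1-\vartheta)\kappa$, for $0\le\vartheta\le1$. For fixed $K$ the term $[f]_0$ is compact, so all these operators are semi-Fredholm. At $\vartheta=0$ the operator is diagonal and has index zero. ∎

**Lemma 6.** *For large $K$, every solution of (3.5) with $\mathsf df\in H^6$ satisfies*
$$[f]_0+|\dot b|\le C(\|g\|_6+|g_0|).$$

*Proof.* Otherwise there is a sequence with $K\to\infty$, $[f]_0+|\dot b|=1$ and $\|g\|_6+|g_0|\to0$. By Lemma 5, $\|\mathsf df\|_6$ is bounded. Hence $[f]_0=\|f\|_0+o(1)$. Also, the part of $f$ outside $\{|l|,m\le Z\}$ is small in $H^5$ for large $Z$, uniformly in $K$. Pass to a subsequence along which $\dot b$ and all the coefficients $f_{l,m}$ converge.

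For a fixed site,
$$my-\nu\sigma=m(\theta+\beta_0)+l\tau+O(\varepsilon)\qquad\text{at }\tau=\varepsilon t,$$
and $my+\nu\sigma$ is obtained by reflection in $x$. So each eigenfunction, composed with $\Phi$, is asymptotic to a smooth function of $(t,\tau,x)$ which solves the free wave equation for every $\tau$.

Averages of smooth periodic functions along $\tau=\varepsilon t$ converge to averages over $(t,\tau)$. It follows that $h=f\circ\Phi$ has a two-scale limit $h_\infty\in L^2_\tau H^5_{t,x}$. This limit is a free wave, and $(h_\infty,\lim\dot b)\ne0$.

Return to the variables $(t,x)$, and test the first equation of (3.5) against $\cos(\omega_jt-l\varepsilon t)\,\hat e_j$. Move $\varepsilon^{-1}\Box_c$ onto the test function. The term $\varepsilon^{-1}(\Box^0_\beta-\Box^0_c)$ disappears in the limit, because $F_3=O(\varepsilon^2)$. The resulting functionals, and the one in the second equation of (3.5), are uniformly bounded on $H^5$. We may therefore pass to the limit.

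For $j=-1$ we obtain $(1+4l)(h_\infty)_{-1,l}=0$, so the auxiliary component vanishes. For $j\ge0$ we obtain the linearization of (2.3). The second equation gives $\ell(h_\infty,\lim\dot b)=0$. By (A2), $(h_\infty,\lim\dot b)=0$, a contradiction. ∎

*Proof of Proposition 2.* Take $(g_1,g_2,g_3)=-F(w)$. By Lemmas 5 and 6, the system (3.5) has index zero and is injective. Hence it is solvable. For $s\ge6$ in any fixed bounded range and $K$ large,
$$\|f\|_s+|\dot b|\le C_s\big(\|g\|_s+W_s(\|g\|_6+|g_0|)\big).$$

In the third linearized equation replace $c$ by $\tilde c$:
$$(\partial_t+\tilde c\,\partial_x)\dot\beta=g_3-\varepsilon(1+\beta_x)\dot u .$$
In the coordinates $(t,x+\beta)$ the vector field has constant speed $\lambda$. Its divisors are $\varepsilon(l+\alpha m)$, which vanish only for $l=m=0$. So the equation is solvable if its right-hand side has zero mean against $1+\beta_x$, and we arrange this by the choice of $g_0$. By (A3), solving it costs one derivative and a factor $CK$.

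Finally discard the auxiliary component of $h$. We obtain
$$\|\dot w\|_s\le K^C\big(\|F(w)\|_{s+C}+W_s\|F(w)\|_C\big).$$
The only errors made are $(\Box_\beta^0-\Box_c^0)h$ and $(\tilde c-c)\dot\beta_x$. Both are bounded by $K^C\|F(w)\|_C^2$. The losses of derivatives do not depend on $s$, so the statement follows for $s_1$ large. ∎

*Proof of Theorem 1.* Fix $n'\ge s_1$, and put $a=4n'+2$ and $S=9n'+6$. Increase $C_1$ so that $\Theta$ also bounds the tame constants of $F$. Let $N_0=16\Theta^3$ and $N_{i+1}=N_i^{3/2}$. Choose $n_*$ so that $\|F(w^*)\|_0\le N_0^{-a}$ for large $K$.

Start from $w^{(0)}=w^*$. Obtain $w^{(i+1)}$ by adding to $w^{(i)}$ the correction of Proposition 2, truncated to frequencies at most $N_i$. Set
$$\epsilon_i=\|F(w^{(i)})\|_0,\qquad E_i=\|F(w^{(i)})\|_{s_1},\qquad U_i=1+\|w^{(i)}-w^*\|_{S+s_1}.$$
Frequency splitting and Taylor's formula give
$$E_i\le N_i^{s_1}\epsilon_i+\Theta N_i^{s_1-S}U_i,\qquad U_{i+1}\le(1+\Theta N_i^{s_1})U_i,$$
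$$\epsilon_{i+1}\le2\Theta^3E_i^2+\Theta^2N_i^{s_1-S}U_i .$$
By induction,
$$\epsilon_i\le N_i^{-a},\qquad U_i\le N_i^{2s_1+2},\qquad \|w^{(i+1)}-w^{(i)}\|_{n'}\le N_i^{n'}\Theta E_i\le N_i^{-1}.$$
The iterates therefore stay in the required ball. They converge to a zero $w$ of $F$ with $\|w-w^*\|_{n'}\le\Theta^{-1}$. Since $w^*-w_0=O(\varepsilon)$, taking $n'$ large gives (1.3). ∎

## 4. Wave packets and proof of Theorem 2

Put $D_j=G_{0j}-G_{00}$ for $1\le j\le\infty$.

**Lemma 7.** *One has $D_j>0$ for all $j\ge1$. For large $j$, $D_j$ is a rational function of $\omega_j$ with rational coefficients, and*
$$D_j=D_\infty+\frac{855}{128\,\omega_j^2}+O(\omega_j^{-3}),\qquad D_\infty=\frac{155}{1792}.$$

*Proof.* With $z=\sin^2x$ one has $e_0=\sqrt{3/2}\cos^4x$ and
$$\frac q\mu dx=(z^{-2}-1)\,dz,\qquad M_0=3z^2-2z^3,\qquad S_0=-3z^2(1-z)^2 .$$
Hence $G_{00}=3/7+1/28=13/28$.

For general $j$, write $\omega=\omega_j$. The eigenvalue equation gives
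$$\sin2x\,M_j''=-6S_j',\qquad \sin2x\,(S_j''+4\omega^2S_j)=-6M_j'.$$
Let $y_k=\int\cos^k2x\,dM_j$ and $\pi_k=\int\cos^k2x\sin2x\,S_j\,dx$, so that $y_0=1$. Integration by parts gives
$$(k+1)y_{k+1}-ky_{k-1}=6k\pi_{k-1},\qquad (\omega^2-(k+1)^2)\pi_k+k(k-1)\pi_{k-2}=-\tfrac32y_k .$$
For fixed $k$ and large $\omega$ these moments are rational in $\omega$, and $\pi_k=O(\omega^{-2})$. In particular
$$y_1=y_3=0,\qquad y_2=\frac12-\frac9{2(\omega^2-1)},\qquad y_4=\frac38-\frac{27}{4\omega^2}+O(\omega^{-4}).$$
Another integration by parts yields
$$(M_0,M_j)=\int\big(\tfrac32-3z+z^2+z^3-\tfrac12z^4\big)dM_j=\frac{11+14y_2-y_4}{32}=\frac{141}{256}-\frac{225}{128\,\omega^2}+O(\omega^{-4}).$$
For $j\ge1$ we have $y_4\le y_2$ and $y_2\ge13/35$. Therefore $G_{0j}\ge(M_0,M_j)\ge554/1120>13/28$.

Finally, by (2.2),
$$(\omega\pm4)^2\|M^\pm_{0j}\|^2=\int q\,\big[16e_0^2(M_j'+S_j')+e_0'^2(M_j'-S_j')\pm16\omega e_0e_0'S_j\big]dx .$$
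This is a finite rational combination of the $y_k$, $\pi_k$ and $\omega\pi_k$. It tends to the mean of $q(16e_0^2+e_0'^2)=24q\cos^6x$, which is $135/8$. Inserting these values in (2.4) gives the expansion. ∎

As a check, the frequency of the lowest mode in the proper time of the centre is $4+4(\frac32-\frac{13}{28})|z_0|^2$ to first order. In the normalization of [12] one has $|z_0|^2=16\epsilon^2$, and this reproduces the coefficient $464/7$ found there.

**Lemma 8.** *Let $\Omega_j=\omega_jD_j$. For $J$ large, the only solution of $\Omega_j=l\,\Omega_J$ with $j\ge1$ and $l\in\mathbb Z$ is $(j,l)=(J,1)$.*

*Proof.* By positivity $l\ge1$, and so $\omega_j\ge\omega_J/2$. By Lemma 7, $\Omega_j=P(\omega_j)/Q(\omega_j)$, with coprime integer polynomials and $\deg Q\ge1$. The greatest common divisor of $P(\omega_j)$ and $Q(\omega_j)$ divides their resultant. Hence the reduced denominator of $\Omega_j$ is comparable to $\omega_j^{\deg Q}$.

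If $\Omega_j=l\Omega_J$, this denominator divides that of $\Omega_J$. Thus $\omega_j\le C\omega_J$ and $l\le C$. Lemma 7 now gives $\omega_j-l\omega_J=O(1/\omega_J)$, so $\omega_j=l\omega_J$ and $D_j=D_J$. Since $D_j$ is eventually strictly monotone, $j=J$. ∎

From now on $\omega=\omega_J$ and $\eta=\omega^{-5/4}$, and $o(1)$ refers to $J\to\infty$. Set
$$\Delta_k=\frac{k\omega}{\omega_{kJ}}D_J-D_{kJ}\quad(k\ge2),\qquad \Delta_\infty=\frac\omega{2J}D_J-D_\infty .$$
Since $k\omega/\omega_{kJ}\ge1+2/\omega$, Lemma 7 gives $\Delta_k\ge D_\infty/\omega$ for $2\le k\le\infty$ and large $J$. Note that $\eta\log\omega=o(1/\omega)$.

**Lemma 9.** *For $J$ large, (2.6) has a real analytic curve of solutions $(a,b)$, parametrized by $\rho=a_1/a_0\in(-\eta,\eta)$. With $I=a_0^2$, one has*
$$\sum_{k\ge2}2^k|a_k|=o(1)|a_1|,\qquad \frac bI=G_{00}+O(\eta\log\omega),\qquad \frac1{I\omega}=D_J+O(\eta\log\omega).$$
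*The errors vanish at $\rho=0$, and (A1) holds along the whole curve.*

*Proof.* Write $a_k=\sqrt I(\rho/\eta)^kx_k$, with $x_0=1$ and $x_1=\eta$. Then (2.6) becomes
$$\Big(\frac bI+\frac k{I\omega_{kJ}}\Big)x_k=X_k:=\sum_{k_1-k_2+k_3=k}C_{kJ,k_1J,k_2J,k_3J}\,(\rho/\eta)^{2k_2}x_{k_1}x_{k_2}x_{k_3}.$$
Work in the complex ball $\sum_{k\ge2}2^k|x_k|\le\eta$, with complex $|\rho|<\eta$. By Lemma 1, $X_k=G_{0,kJ}x_k+O(\eta^2\log\omega)$ in this weighted norm.

The equations for $k=0,1$ give $b/I=X_0$ and $1/(I\omega)=X_1/\eta-X_0$. The other equations then take the form $\Delta_kx_k=O(\eta^2\log\omega)$. This is a fixed point problem for a holomorphic map of the ball into a ball of radius $o(\eta)$. By Cauchy's estimates the map is a contraction on the smaller ball. Its fixed point is analytic in $\rho$, and real for real $\rho$.

Lemma 1 also gives $\bar u+1/(2J)=I\Delta_\infty(1+o(1))$. By (2.7), this implies (A1). ∎

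**Lemma 10.** *For $J$ large, the analytic function $\alpha(\rho)$ is not constant.*

*Proof.* The coefficient of $a_0a_1^2a_2$ in $\mathcal H$ is
$$4\Gamma=(M^-_{0J},M^-_{J,2J})+(S_J,M^+_{0,2J}).$$
Up to $O(\rho^4)$, the equations (2.6) give
$$\frac{a_2}{a_0}=\frac\Gamma{\Delta_2}\rho^2,\qquad \frac bI=G_{00}+G_{0J}\rho^2,\qquad \frac1{I\omega}=D_J+\Big(G_{JJ}-G_{0J}+\frac{2\Gamma^2}{\Delta_2}\Big)\rho^2 .$$
The first harmonic of $\bar u$ is $2IC'_{0J}\rho\cos2J\zeta+O(\rho^3)$. Expanding the harmonic mean in (2.7), we find
$$-\omega\alpha=\frac{D_\infty+\big(G_{J\infty}-G_{0J}+2C_{0J}'^2/\Delta_\infty\big)\rho^2}{D_J+\big(G_{JJ}-G_{0J}+2\Gamma^2/\Delta_2\big)\rho^2}+O(\rho^4).\tag{4.1}$$

By (2.2), $|M^\pm_{jk}|\le2\sqrt{M_j'M_k'}/|\omega_j\pm\omega_k|$. With (2.5), this shows that $\|M^-_{0J}\|$ and $\|M^+_{0,2J}\|$ are $O(\omega^{-1})$, while $\|M^-_{J,2J}\|$ and $\|S_J\|$ are $O(1)$. Hence $\Gamma=O(\omega^{-1})$. The same bound gives $C'_{0J}=O(\omega^{-3/2})$.

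We also have $G_{JJ}=O(\log\omega)$ and $D_J-D_\infty=O(\omega^{-2})$. The coefficient of $\rho^2$ in (4.1) is therefore $(G_{J\infty}-G_{JJ}+o(1))/D_J$. It suffices to show that
$$G_{J\infty}-G_{JJ}=(M_J,2x/\pi-M_J)-\tfrac12\|S_J\|^2$$
has a positive limit.

Let $\mathsf u(\xi)=\sqrt{\pi/2}\,J_1(\xi)/\xi$, where $J_1$ is the Bessel function. Thus $\mathsf u''+3\mathsf u'/\xi+\mathsf u=0$. Define
$$\mathsf m=\int_0^\xi\xi^3(\mathsf u^2+\mathsf u'^2),\qquad \mathsf s=\xi^3\mathsf u\mathsf u',\qquad \mathsf g=\mathsf m/\xi .$$
By the Mehler–Heine formula [15, Theorem 8.1.1], $\omega M_J(\xi/\omega)\to2\mathsf m/\pi$ and $\omega S_J(\xi/\omega)\to2\mathsf s/\pi$. By (2.5), $|M_J-2x/\pi|\le C\omega^{-1}\log(2+\omega x)$. Dominated convergence gives
$$G_{J\infty}-G_{JJ}\to\frac8{\pi^2}\Big(\int_0^\infty\mathsf g(1-\mathsf g)\frac{d\xi}\xi-\frac Y2\Big),\qquad Y=\int_0^\infty\xi^3\mathsf u^2\mathsf u'^2d\xi .$$

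The differential equation gives $\mathsf m=\xi\mathsf m'+3\mathsf s$, that is $\mathsf g'=-3\mathsf s/\xi^2$. It also gives $\int\xi^3\mathsf u^4=3Y$. Since $\mathsf g(0)=0$ and $\mathsf g(\infty)=1$,
$$\tfrac12=\int\mathsf g\mathsf g'=-3\int\mathsf m\,\mathsf u\mathsf u'=\tfrac32\int\mathsf m'\mathsf u^2=6Y .$$

We claim that $\mathsf g\le1$. At a local maximum of $\mathsf g$ one has $\mathsf s=0$ and $\mathsf s'=\xi^3(\mathsf u'^2-\mathsf u^2)\ge0$. This forces $\mathsf u=0$, and then $\mathsf g=\mathsf y'^2$, where $\mathsf y=\xi^{3/2}\mathsf u$. The function $\mathsf y'^2+(1-\frac3{4\xi^2})\mathsf y^2$ increases to $1$, which proves the claim.

Since $\mathsf u^2+\mathsf u'^2$ decreases, we have $\xi\mathsf g'\le3\mathsf g$. Hence
$$\tfrac12=\int(1-\mathsf g)\mathsf g'\le3\int\mathsf g(1-\mathsf g)\frac{d\xi}\xi .$$
The limit is therefore at least $\frac8{\pi^2}(\frac16-\frac1{24})=\pi^{-2}$. ∎

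**Lemma 11.** *For $J$ large, (A2) holds for all but countably many $\rho\in(0,\eta)$.*

*Proof.* In a fixed sector, $l/\omega_j\to1/(2J)$ as $j\to\infty$. By Lemmas 1 and 9, $\mathcal A_r$ is the sum of $I\Delta_\infty$ times the identity, a compact operator, and an operator of norm $O(I\eta\log\omega)$. The last bound is uniform in $r$. So each $\mathcal A_r(\rho)$ is an analytic family of Fredholm operators of index zero.

At $\rho=0$, the operator is diagonal on the modes $j\ge1$, with entries $I(l\Omega_J-\Omega_j)/\omega_j$. By Lemma 8 these vanish only at $(J,1)$, which lies in the sector $0$. The sites $(0,\pm l)$ with $l\ne0$ form a $2\times2$ block of determinant $-l^2/16$. Hence $\mathcal A_r(0)$ is invertible for $r\ge1$. By the analytic Fredholm theorem, $\mathcal A_r(\rho)$ is invertible outside a discrete set.

For the sector $0$, restrict the map $(h,\dot b)\mapsto\mathcal A_0h+\dot b\,a$ to variations with $\dot a_1=0$, and divide the row $k=1$ by $\rho$. This is again an analytic Fredholm family of index zero. At $\rho=0$ the rows $k\ge2$ are diagonal, with entries $I\Delta_k$. The rows $k=0,1$ act on $(\dot a_0,\dot b)$ by the matrix
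$$\begin{pmatrix}-2IG_{00}&\sqrt I\\-2IG_{0J}&\sqrt I\end{pmatrix},$$
which is invertible because $D_J\ne0$. So, outside a discrete set of $\rho$, the unrestricted map is onto, and its kernel is spanned by the tangent to the curve of Lemma 9.

Differentiate $\beta_\tau+\bar u(1+\beta_\theta)=\alpha$ in $\rho$, and average against the invariant density $1+\beta_\theta$. This shows that $\ell$ takes the value $\alpha'(\rho)$ on the tangent. By Lemma 10, the zeros of $\alpha'$ are discrete. ∎

The last lemma uses the method of Peres and Schlag [13].

**Lemma 12.** *Let $\kappa$ be a Lipschitz function on an interval $\mathcal I$, and let $\mathcal Z$ be a countable set. Then some $\alpha\in\mathcal I\setminus\mathcal Z$ satisfies (A3) with $\kappa=\kappa(\alpha)$.*

*Proof.* We may suppose that $\mathcal I$ is a closed dyadic interval. Let $C_0=1+\sup|\kappa|$, let $m_0^2$ exceed the Lipschitz constant, and put $\gamma=4^{-p}$ with $p$ large.

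It is enough to impose (A3) when $\gcd(l,m)^2\le C_0/\gamma$. For the other pairs, the first condition for the reduced pair gives $|2m(l+\alpha m)|\ge C_0$, which implies both conditions.

Each condition excludes an interval of length at most $2\gamma/m^2$, lying within $C_0/m^2$ of $-l/m$. Let generation $n\ge0$ consist of the intervals with $2^n\le m<2^{n+1}$, together with the $n$-th point of $\mathcal Z$. Distinct fractions of this generation are at least $4^{-n-1}$ apart, and each comes from at most $C2^p$ pairs. So an interval of length $4^{-n}$ meets at most $C2^p$ sets of generation $n$.

Set $\mathcal I_n=\mathcal I$ for $n<0$. Let $\mathcal I_n$ be the union of the closed dyadic intervals of length $4^{-n-p}$ in $\mathcal I_{n-1}$ which meet no set of generation $n$. The set $\mathcal I_{n-p}$ is either $\mathcal I$ or a union of intervals of length $4^{-n}$. Therefore
$$|\mathcal I_{n-1}\setminus\mathcal I_n|\le C2^{-p}|\mathcal I_{n-p}|,$$
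with $C$ independent of $n$ and $p$. If $3C2^{-p}\le1/p$, induction gives $|\mathcal I_n|\ge(1-1/p)|\mathcal I_{n-1}|$. The compact sets $\mathcal I_n$ are thus nested and non-empty. Any point of their intersection has the required properties. ∎

*Proof of Theorem 2.* Along the curve of Lemma 9,
$$p_1/p_0=\rho\,\hat e_J(0)/\hat e_0(0),$$
and $\hat e_J(0)$ is comparable to $\omega^{3/2}$. Since $\eta\,\omega^{3/2}\to\infty$, for large $J$ there is an interval of $\rho\in(0,\eta)$ on which $p_1/p_0\in\mathcal R$. Lemma 9 also gives $\sum_{k\ge2}|p_k|=o(1)\,p_1$, and (A1).

By Lemma 10 we can shrink the interval so that $\alpha'\ne0$ on its closure. Then $\alpha$ can be used as the parameter, and $\kappa$ is a Lipschitz function of it. Apply Lemma 12, taking for $\mathcal Z$ the exceptional set of Lemma 11. The resulting packet satisfies (A2) and (A3). ∎

Theorems 1 and 2 give an affirmative answer to the question of [12], in the dimension of the example worked out there. The two leading modes can be comparable at the centre, although most of the total energy lies in the lower one. The periods diverge as the amplitude tends to zero. We do not decide whether multi-mode families of bounded period exist, and we do not treat other dimensions.
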